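# Long Time Behavior of an Expanding Drop of Ideal Fluid

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a bounded drop of incompressible, inviscid, irrotational fluid moving by inertia in vacuum, in any dimension $n\ge2$. We prove that the Dirichlet ellipsoids which flatten into a sheet are nonlinearly stable for all time. This covers every non-stationary Dirichlet ellipse in the plane and almost every Dirichlet ellipsoid in space. A small irrotational perturbation produces a global smooth solution, which after rescaling converges at the rate $1/t$ to a nearby piece of hypersurface. We also prove global existence for thin expanding sheets far from any ellipsoid. The proof is a Nash–Moser scheme with the limiting hypersurface among the unknowns.

## 1. Introduction

### 1.1. The Equation and the Main Results

Let $\Omega(t)\subset\mathbb R^n$ be a smooth bounded domain filled with an ideal liquid and surrounded by vacuum. Without gravity and surface tension, an irrotational motion obeys

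$$
\begin{gathered}
\partial_tu+u\cdot\nabla u+\nabla p=0,\quad \operatorname{div}u=0,\quad \operatorname{curl}u=0\quad\text{in }\Omega(t),\\
p=0\ \text{ on }\partial\Omega(t),\qquad \partial\Omega(t)\text{ moves with the fluid.}
\end{gathered}\tag{E}
$$

Smooth solutions exist locally in time and are unique under the Taylor sign condition $\partial_\nu p<0$ [16, 18, 28]. This condition holds unless $u$ is constant, because $-\Delta p=|\nabla u|^2$.

Let $B$ be the unit ball. The classical global solutions of (E) are *Dirichlet's ellipsoids* [9, 19, 22, 25]:

$$
\Omega_*(t)=A(t)B,\qquad u_*=\dot AA^{-1}x,\qquad p_*=\tfrac\lambda2\big(1-|A^{-1}x|^2\big),
$$

where $A=\operatorname{diag}(a_1,\dots,a_n)$ and

$$
\prod a_i=1,\qquad \ddot a_i=\frac{\lambda}{a_i},\qquad \lambda=\frac{\sum(\dot a_i/a_i)^2}{\sum a_i^{-2}}.\tag{1.1}
$$

The limits $\dot a_i(\infty)\geq0$ exist. We call the ellipsoid *flattening* if $n-1$ of them are positive, and we number the axes so that these are the first $n-1$. Its diameter is then of order $t$ and its thickness of order $t^{1-n}$. For $n=2$ every non-stationary solution of (1.1) is flattening. For $n=3$ the flattening solutions form an open set of full measure (Appendix A).

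The question arises: *does a drop that starts close to such an ellipsoid remain smooth forever, and what shape does it approach?* Write $y=(\bar y,y_n)$, and let $\mathbb D$ be the closed unit ball of $\mathbb R^{n-1}$.

**Theorem 1.1.** *Let $n\geq2$ and let $A(t)$ be flattening. For every $\ell\in\mathbb N$ and $\delta>0$ there are $k\in\mathbb N$ and $\varepsilon>0$ with the following property. Let $\Omega_0=\eta_0(B)$ with $\eta_0\in C^\infty(\bar B;\mathbb R^n)$. Let $u_0$ be smooth, divergence free and curl free on $\bar\Omega_0$, and assume*

$$
|\eta_0-A(1)y|_{C^k}+|u_0\circ\eta_0-\dot A(1)y|_{C^k}\le\varepsilon .
$$

*Then the solution of (E) with these data at $t=1$ exists and is smooth for all $t\ge1$. Its domain is the image of $B$ under an embedding*

$$
\eta(t,y)=R(t,\bar y)\,A(t)y+t\,Z(t,\bar y)\,e_n,\tag{1.2}
$$

*and for all $t\geq1$*

$$
|R-1|_{C^\ell}+|Z|_{C^\ell}+|u\circ\eta-\dot Ay|_{C^\ell}\le\delta .
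$$

*There are $R_\infty,Z_\infty\in C^\infty(\mathbb D)$ such that, for every $j$,*

$$
|R-R_\infty|_{C^j}+|Z-Z_\infty|_{C^j}+|u\circ\eta-\eta/t|_{C^j}\le \frac{C_j}t,\qquad p\circ\eta\asymp t^{-2n}(1-|y|^2).\tag{1.3}
$$

Thus $t^{-1}\Omega(t)$ converges to a smooth hypersurface with boundary. The next theorem shows that this limit need not be flat or have an elliptic rim. Call $(R,Z)\in C^\infty(\mathbb D)^2$ *admissible* if

$$
R>0,\qquad R+\bar y\cdot\nabla R>0\quad\text{on }\mathbb D.\tag{1.4}
$$

**Theorem 1.2.** *Let $(R^0,Z^0)$ be admissible, of any size, and put $A(t)=\operatorname{diag}(t,\dots,t,t^{1-n})$. At time $T$, let $\Omega(T)$ be given by (1.2) with $(R,Z)=(R^0,Z^0)$. Let $u(T)$ be the gradient of the harmonic function with boundary values $|x|^2/2T$. If $T$ is large enough, the solution of (E) is smooth for all $t\ge T$ and satisfies (1.2) and (1.3). Moreover $(R_\infty,Z_\infty)\to(R^0,Z^0)$ in $C^\infty$ as $T\to\infty$.*

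**Remark 1.** By the scaling invariance of (E), Theorem 1.2 concerns sheets of unit size and thickness of order $T^{-n}$. The middle surface may be any smooth graph over a strictly star-shaped domain.

**Remark 2.** For $n=2$, Theorem 1.1 also applies to the time-reversed motion, so the perturbed solutions exist for all $t\in\mathbb R$.

### 1.2. Idea of the Proof

The method comes from Shao's work on a damped elastic membrane [24], which builds on Hintz and Vasy [15]. The possible limits of that membrane form an infinite dimensional family, and Shao makes the limit one of the unknowns of a Nash–Moser scheme. He solves the linearized equation in two steps. An energy estimate first allows some growth. A bootstrap then trades finitely many derivatives for decay.

System (E) has no damping, but the expansion supplies one. In the variables $\tau=\log t$ and $X=x/t$, a particle obeys

$$
X''+X'=-\nabla p .
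$$

The rescaled drop has thickness $h\asymp e^{-n\tau}$, and the pressure is of order $h^2$. At $h=0$ we see a damped membrane for which every shape is an equilibrium. This is the structure that the second step needs.

The difficulty lies in the first step. The number of derivatives spent in the bootstrap is proportional to the growth exponent. Hence the scheme is tame only if the energy of order $s$ grows like $e^{\kappa\tau}$ with $\kappa$ *independent of $s$*. But the rim of the rescaled drop has radius of curvature $h^2$, and the usual elliptic estimates lose a power of $h$ with every derivative.

We avoid this loss by measuring regularity through the degree of approximating polynomials on $B$. The Leray projection of an ellipsoid preserves the degree of polynomials, however thin the ellipsoid is. It therefore commutes with the operator $\Lambda$ that defines our norms. The normal trace intertwines $\Lambda$ with its counterpart on $\partial B$. The actual shape of the drop then enters only through uniformly smooth coefficients, whose commutators with $\Lambda^s$ are of lower order uniformly in $h$.

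### 1.3. Outline of the Paper

- Section 2 introduces the unknowns and the function spaces.
- Section 3 proves a uniform elliptic estimate and reduces (E) to an evolution equation for four functions on $\mathbb D$.
- Section 4 proves the energy and decay estimates for the linearized equation.
- Section 5 carries out the iteration and proves both theorems.
- Appendix A treats the system (1.1).

### 1.4. Scope of the Model

Irrotationality is used throughout. We prove nothing about perturbations with vorticity, or about the exceptional ellipsoids that collapse in two directions. Surface tension and self-gravitation are absent, and neither would be a small correction on a sheet of vanishing thickness. A uniform gravitational field is allowed, since it disappears in a freely falling frame. We have not tried to optimize $k$.

### 1.5. Comparison with Other Free Boundary Problems

Global smooth water waves are known for small localized perturbations of an unbounded flat surface; see for instance [1, 10, 12, 17, 29]. Those proofs rest on dispersion to spatial infinity, which a drop lacks. For a self-gravitating planar drop, Bieri, Miao, Shahshahani and Wu [5] obtained a lifespan of order $\varepsilon^{-2}$. Smooth free surfaces can also break down in finite time by self-intersection [6, 8].

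Sideris [25] studied the affine motions of compressible and incompressible fluids in vacuum. Hadžić and Jang [13] and Shkoller and Sideris [26] proved global existence near the compressible ones. A gas expands in all directions, so its rescaled domain converges to a solid body. An incompressible drop must instead degenerate, and the curvature of its rim grows like $t^{2n-1}$. Linear perturbations of such flows were studied by Ovsyannikov's school [3, 22]. To our knowledge the nonlinear problem has remained open, and Theorem 1.1 gives the first open set of data for (E) with a bounded fluid region and global smooth solutions.

Nash–Moser methods were applied to the local problem by Lindblad [18] and Lannes [20], and uniformly in the depth by Alvarez-Samaniego and Lannes [2]. Our linearized variables are the good unknowns of [20]. Invariant spaces of polynomial vector fields in an ellipsoid are classical in the theory of rotating fluids [4]. The commutation of a Leray projection with a Legendre operator appears in work of Colin de Verdière and Vidal [7].

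## 2. Functional Settings

### 2.1. Notation

Put $\tau=\log t$ and $\Omega(t)=t\,\omega(\tau)$. Write the velocity potential as $|x|^2/2t+t\,\vartheta(\tau,x/t)$, and put $v=\nabla\vartheta$. Then $u=x/t+v$, and (E) becomes

$$
\Delta\vartheta=-n\ \text{ in }\omega,\qquad \partial\omega\text{ moves with velocity }v,\qquad \partial_\tau\vartheta+\vartheta+\tfrac12|v|^2=0\ \text{ on }\partial\omega .\tag{2.1}
$$

The pressure is $p=-(\partial_\tau\vartheta+\vartheta+\frac12|v|^2)$, so $-\Delta p=|\nabla v|^2-n$.

Let $\alpha(\tau)=A(t)/t=\operatorname{diag}(\alpha_1,\dots,\alpha_{n-1},h)$. In both theorems,

$$
\alpha_i'/\alpha_i\ \ (i<n)\quad\text{and}\quad h'/h+n\quad\text{are }O(e^{-\tau})\text{ together with all their derivatives.}\tag{2.2}
$$

This is clear in Theorem 1.2, and it is proved in Appendix A for Theorem 1.1. In particular $\alpha_i\asymp1$ and $h\asymp e^{-n\tau}$.

The unknown is a quadruple of smooth functions on $\mathbb D$,

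$$
U=(\zeta,\Theta),\qquad \zeta=(R,Z)\ \text{admissible},\qquad \Theta=(\phi,w).
$$

It determines

$$
X=R\,\alpha y+Ze_n,\qquad \vartheta^\sharp=\phi+hRy_nw .\tag{2.3}
$$

By (1.4), the horizontal part of $X$ is a diffeomorphism of $\mathbb D$ onto its image. Hence $X$ embeds $\bar B$. We put $\omega=X(B)$ and identify functions on $\omega$ with their pullbacks to $B$. We let $\vartheta$ solve $\Delta_X\vartheta=-n$ with $\vartheta=\vartheta^\sharp$ on $\mathbb S=\partial B$.

Here $\nabla_X$ and $\Delta_X$ are derivatives in $\omega$. From now on $\nabla$ is the gradient in $y$, and a prime is the $\tau$-derivative at fixed $y$. With

$$
\mathsf D=\operatorname{diag}(1,\dots,1,h),\quad \nabla_h=\mathsf D^{-1}\nabla,\quad M=(\nabla X)\mathsf D^{-1},\quad J=\det M,\quad G=JM^{-1}M^{-T},
$$

we have $\nabla_X=M^{-T}\nabla_h$ and $\Delta_X=J^{-1}\operatorname{div}_hG\nabla_h$. The last column of $M$ is $Re_n$, so $M$, $M^{-1}$ and $G$ are bounded uniformly in $h$. We also put

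$$
\varrho=\tfrac12(1-|y|^2),\qquad N=-\nabla_X\varrho .
$$

**Norms.** Identify functions on $B$ with the functions on

$$
S^{n+1}=\{(y,z)\in\mathbb R^n\times\mathbb R^2:|y|^2+|z|^2=1\}
$$

that are invariant under rotations of $z$. Surface measure pushes forward to a multiple of Lebesgue measure on $B$. Let $\mathcal P_d$ be the space of polynomials in $y$ of degree at most $d$. The invariant spherical harmonics of degree $d$ form the orthogonal complement $\mathcal Q_d$ of $\mathcal P_{d-1}$ in $\mathcal P_d\subset L^2(B)$. Define

$$
\Lambda^2=1+\tfrac{n^2}4-\Delta_{S^{n+1}}\ \text{ on }B,\qquad \Lambda^2=1+\tfrac{(n-2)^2}4-\Delta_{\mathbb S}\ \text{ on }\mathbb S,\qquad \|f\|_s=\|\Lambda^sf\|_{L^2}.
$$

Then $\Lambda^2$ has the same eigenvalue $1+(d+n/2)^2$ on $\mathcal Q_d$ and on the spherical harmonics of degree $d+1$ on $\mathbb S$.

Functions on $\mathbb D$ are regarded as functions on $B$. They are exactly the functions invariant under rotations of $(y_n,z)$, so the spectral projections of $\Lambda$ preserve them.

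These are Sobolev norms on a sphere, so the interpolation, product and composition estimates of Moser hold. We also use the Kato–Ponce commutator estimate [27, Chapter 3]. There is $s_0=s_0(n)$ such that, for $s\geq1$ and $\nu\in\{0,\frac12\}$,

$$
\|[\Lambda^s,a]f\|_\nu\le C_s\big(\|a\|_{s_0}\|f\|_{s-1+\nu}+\|a\|_{s+s_0}\|f\|_0\big).\tag{2.4}
$$

Markov's inequality $|\nabla f|_{C^0}\le Cd^2|f|_{C^0}$ on $\mathcal P_d$ gives $|f|_{C^j}\le C_j\|f\|_{2j+s_0}$. Also $\|f\|_j\le C_j|f|_{C^j}$. Hence the norms $\|\cdot\|_s$ define the topology of $C^\infty(\bar B)$.

**Uniformly tame maps.** A smooth map $F(\tau,U)$, defined for $\tau\geq0$ and with values in $C^\infty(\bar B)$, is of *class $\mathcal O$* if for all $i,j$ there is $r$ such that, for all $s$,

$$
\|\partial_\tau^iD^jF[V_1,\dots,V_j]\|_s\le C_s\Big((1+\|U\|_{s+r})\prod_l\|V_l\|_r+\sum_l\|V_l\|_{s+r}\prod_{l'\ne l}\|V_{l'}\|_r\Big).
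$$

Here $D$ is the derivative in $U$. The constant $C_s$ must be independent of $\tau$, and it may depend on $U$ only through a bound for $\|U\|_r$ and positive lower bounds in (1.4). A family of linear operators is of class $\mathcal O$ if the same estimates hold with its argument counted as one more $V_l$. The class is closed under products and compositions, as in [14]. We need two subclasses:

- $F\in\mathcal O_1$ if $F(\tau,\zeta,0)\in e^{-\tau}\mathcal O$.
- $F\in\mathcal O_2$ if $F(\tau,\zeta,0)\in e^{-2\tau}\mathcal O$ and $D_\Theta F(\tau,\zeta,0)\in e^{-\tau}\mathcal O$.

Linear operators of class $\mathcal O$ preserve both subclasses. Moreover $\mathcal O_1\cdot\mathcal O_1\subset\mathcal O_2$, and $h\mathcal O\subset\mathcal O_2\subset\mathcal O_1$ because $n\geq2$. A superscript $\flat$ means that the values do not depend on $y_n$.

**Paths.** Fix $\tau_0\geq0$. For a $C^1$ path $U(\tau)$ and a continuous path $f(\tau)$ of smooth quadruples, put

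$$
[U]_s=\sup_{\tau\ge\tau_0}\Big(\|\zeta\|_s+e^{\tau/2}\|\Theta\|_s+e^{\tau/2}\|U'\|_s\Big),\qquad [\![f]\!]_s=\sup_{\tau\ge\tau_0}e^{\tau/2}\|f\|_s .
$$

Let $\mathbf E$ be the space of paths with all $[\cdot]_s$ finite that vanish at $\tau_0$. Let $\mathbf F$ be the space of paths with all $[\![\cdot]\!]_s$ finite. Finiteness of $[U]_s$ says that $U$ is a *free* terminal configuration $(\zeta_\infty,0)$ plus a decaying remainder. No constant below depends on $\tau_0$.

Taylor's formula in $\Theta$ has two consequences along such a path. A map in $\mathcal O_1$ and its derivatives in $\zeta$ are $O(e^{-\tau/2})$. The full derivative of a map in $\mathcal O_2$ is $O(e^{-\tau/2})$. Both statements hold with tame bounds in terms of $[U]_{s+r}$.

### 2.2. Function Theoretic Lemmas

**Lemma 2.1.** *Every $f\in C^\infty(\bar B)$ has a unique decomposition into smooth functions*

$$
f=f_{[0]}(\bar y)+y_nf_{[1]}(\bar y)+\varrho f_{[2]} .
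$$

*The maps $f\mapsto f_{[i]}$, $f\mapsto\partial_if$ and $f\mapsto If=\int_0^{y_n}f$ are bounded from $\|\cdot\|_{s+r}$ to $\|\cdot\|_s$, with $r=r(n)$. So are restriction to $\mathbb S$ and harmonic extension from $\mathbb S$.*

*Proof.* Define $f_{[0]}+y_nf_{[1]}$ by linear interpolation between the ends of each vertical chord. Then $f_{[1]}$ and $f_{[2]}$ are multiples of first and second divided differences. On polynomials the decomposition is Euclidean division by $\varrho$ in the variable $y_n$.

Thus each map $T$ in the statement raises the degree by at most one and satisfies $|Tf|_{C^0}\le C|f|_{C^2}$. Expand $f=\sum f_d$ in eigenfunctions of $\Lambda$. Markov's and Sobolev's inequalities give $\|Tf_d\|_s\le C_s(1+d)^{s+r-1}\|f_d\|_0$. Sum over $d$. ∎

In particular, a function on $\mathbb S$ has the unique form $f_{[0]}+y_nf_{[1]}$.

Let $Q_h$ be the orthogonal projection of $L^2(B)^n$ onto $\nabla_hH_0^1(B)$. Its kernel $\mathcal W_h$ consists of the fields with $\operatorname{div}_hW=0$, with no boundary condition. For smooth $W\in\mathcal W_h$ put

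$$
\Gamma W=(h\bar y,y_n)\cdot W\big|_{\mathbb S},\qquad\text{so that}\qquad h\int_B\nabla_hg\cdot W=\int_{\mathbb S}g\,\Gamma W.\tag{2.5}
$$

**Lemma 2.2.** *The projection $Q_h$ commutes with $\Lambda$, acting on components. On $\mathcal W_h$ we have $\Gamma\Lambda=\Lambda\Gamma$, and $\|\Gamma W\|_s\le C\|W\|_{s+1/2}$ uniformly for bounded $h$.*

*Proof.* The map $g\mapsto\operatorname{div}_h\nabla_h(\varrho g)$ is an injective endomorphism of $\mathcal P_{d-1}$, hence is onto. So $Q_h$ preserves the fields with components in $\mathcal P_d$. Being self-adjoint, it also preserves those with components in $\mathcal Q_d$. This is the first claim.

Let $W\in\mathcal W_h$ have components in $\mathcal Q_d$. Then $\Gamma W$ has degree at most $d+1$. By (2.5) it is orthogonal on $\mathbb S$ to every $g\in\mathcal P_d$. So it is a spherical harmonic of degree $d+1$, which gives $\Gamma\Lambda=\Lambda\Gamma$.

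Finally, for $f\in\mathcal Q_d$ we have $y\cdot\nabla f-d\,f\in\mathcal P_{d-1}$. Hence

$$
\int_{\mathbb S}f^2=\int_B\operatorname{div}(yf^2)=(n+2d)\int_Bf^2 .
$$

Different values of $d$ give orthogonal traces $\Gamma W$, and the bound follows. ∎

## 3. Tame Estimate I: the Pressure Operator and the Reduced Equation

### 3.1. Tame Elliptic Estimate

Define $\mathcal K=\mathcal K(\tau,U)$ by

$$
-\Delta_X(h^2\varrho\,\mathcal Kf)=f .
$$

For each fixed $h$, elliptic regularity and Lemma 2.1 give $\mathcal Kf\in C^\infty(\bar B)$.

**Proposition 3.1.** *The family $\mathcal K$ is of class $\mathcal O$.*

*Proof.* Let $\pi=h^2\varrho\,\mathcal Kf$, $E=\nabla_h\pi$ and $F=h\,I(Jf)e_n$. The equation says that $GE+F\in\mathcal W_h$. By Lemma 2.2, $\Lambda^{2s}E$ lies in the range of $Q_h$. Therefore

$$
\langle\Lambda^s(GE+F),\Lambda^sE\rangle=0 .
$$

The matrix $G$ is uniformly positive, so $\|E\|_0\le C\|F\|_0$. By (2.4),

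$$
\|E\|_s\le C\|F\|_s+C_s\big(\|E\|_{s-1}+\|G\|_{s+s_0}\|E\|_0\big).
$$

Interpolation absorbs $\|E\|_{s-1}$. This gives a uniform tame bound for $E/h$, hence for $\partial_n\pi/h^2=E_n/h$. Since $\pi-I\partial_n\pi$ does not depend on $y_n$,

$$
\mathcal Kf=\big(I\partial_n\pi/h^2\big)_{[2]} .
$$

Lemma 2.1 now gives the tame bound for $\mathcal K$.

The operator $L=-h^2\Delta_X(\varrho\,\cdot)$ is differential with coefficients in $\mathcal O$. The derivatives of $\mathcal K=L^{-1}$ are therefore estimated by iterating $D\mathcal K=-\mathcal K(DL)\mathcal K$, and likewise in $\tau$. ∎

### 3.2. Structure of the Reduced Equation

Put $m=(e_n-\nabla_XZ)/R\in\mathcal O^\flat$. This vector is normal to the middle surface of the drop, and $m\cdot e_n=1/R$. From $y_n=(X_n-Z)/(hR)$ we obtain

$$
\nabla_Xy_n=h^{-1}m-y_n\nabla_X\log R,\qquad \nabla_Xy_i\in\mathcal O^\flat\quad(i<n).\tag{3.1}
$$

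Thus $\nabla_X$ equals $h^{-1}m\,\partial_n$ plus an operator of class $\mathcal O$. It follows that $-\Delta_X(h^2\varrho|m|^{-2})\in1+h\mathcal O$, and so $\mathcal K1\in|m|^{-2}+h\mathcal O$.

Since $\vartheta^\sharp=\phi+(X_n-Z)w$, we have

$$
\nabla_X\vartheta^\sharp=P+hRy_n\nabla_Xw,\qquad P=\nabla_X\phi+wRm\in\mathcal O_1^\flat,\qquad P\cdot e_n=w .
$$

In particular $\Delta_X\vartheta^\sharp\in\mathcal O_1$, and

$$
\vartheta=\vartheta^\sharp+h^2\varrho\,\mathcal K(n+\Delta_X\vartheta^\sharp)\in\vartheta^\sharp+h^2\varrho\big(n|m|^{-2}+\mathcal O_1\big).
$$

Differentiating gives

$$
v=P+hv^1,\qquad v^1\in-\frac{n\,y_n\,m}{|m|^2}+\mathcal O_1,\qquad \nabla_Xv\in-\frac{n\,m\otimes m}{|m|^2}+\mathcal O_1 .\tag{3.2}
$$

The pressure of a solution is $p=h^2\varrho\,q$, where

$$
q:=\mathcal K\big(|\nabla_Xv|^2-n\big)\in\frac{n(n-1)}{|m|^2}+\mathcal O_1 .\tag{3.3}
$$

We regard $q$ as a function of $(\tau,U)$.

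**Proposition 3.2.** *There are $\mathcal G_1\in\mathcal O_1^\flat$ and $\mathcal G_2\in\mathcal O_2^\flat$ such that the two boundary conditions in (2.1) hold at a given time if and only if, at that time,*

$$
U'=\mathcal G(\tau,U):=\big(\mathcal G_1,\ -\Theta+\mathcal G_2\big).\tag{3.4}
$$

*In that case $v=X'+(\nabla X)b$. The vector field $b=b(\tau,U)$ satisfies*

$$
b\in\mathcal O_1,\qquad b_i\in\mathcal O_1^\flat+h\mathcal O\ \ (i<n),\qquad b\cdot\nabla\varrho=\mu\varrho\ \text{ with }\mu\in\mathcal O_1 .\tag{3.5}
$$

*Proof.* **Step 1: the kinematic condition.** For functions $\gamma=(\gamma_0,\gamma_1)$ on $\mathbb D$ define

$$
\mathcal A\gamma=\big((R+\bar y\cdot\nabla R)\gamma_0,\ (\bar y\cdot\nabla Z)\gamma_0+R\gamma_1\big).
$$

By (1.4), both $\mathcal A$ and $\mathcal A^{-1}$ are of class $\mathcal O$. If $(\hat R,\hat Z)=\mathcal A\gamma$, direct differentiation of (2.3) gives

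$$
\hat R\,\alpha y+\hat Ze_n=(\nabla X)\big(\gamma_0y+h^{-1}\gamma_1e_n\big).
$$

Consequently

$$
(\hat R\,\alpha y+\hat Ze_n)\cdot N=\gamma_0+h^{-1}y_n\gamma_1\quad\text{on }\mathbb S.\tag{3.6}
$$

By (2.2) and (3.2), we can write $v-R\alpha'y=k^0+hk^1$ with

$$
k^0\in\mathcal O_1^\flat,\qquad k^1\in v^1+nRy_ne_n+\mathcal O_1 .
$$

The leading terms in $k^1\cdot m$ are $-ny_n$ and $ny_n$. They cancel, so $k^1\cdot m\in\mathcal O_1$. By (3.1), the field $\tilde b=(\nabla X)^{-1}(v-R\alpha'y)$ therefore satisfies

$$
\tilde b_i\in\mathcal O_1^\flat+h\mathcal O\quad(i<n),\qquad \tilde b_n\in h^{-1}k^0\cdot m+\mathcal O_1 .
$$

By Lemma 2.1, on $\mathbb S$ we have

$$
\tilde b\cdot y=\gamma_0+h^{-1}y_n\gamma_1,\qquad \gamma_0\in\mathcal O_1^\flat,\qquad \gamma_1\in k^0\cdot m+h\mathcal O_1^\flat .
$$

Now $X'=R\alpha'y+R'\alpha y+Z'e_n$. By (3.6), the kinematic condition $(v-X')\cdot N=0$ is equivalent to

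$$
\zeta'=\mathcal A\gamma=:\mathcal G_1 .
$$

In that case $b=\tilde b-\gamma_0y-h^{-1}\gamma_1e_n$. This field is tangent to $\mathbb S$, and (3.5) holds with $\mu=-(b\cdot y)_{[2]}$.

**Step 2: Bernoulli's condition.** Assume $\zeta'=\mathcal G_1$. The remaining condition reads

$$
(\vartheta^\sharp)'+\vartheta^\sharp=X'\cdot v-\tfrac12|v|^2\quad\text{on }\mathbb S .
$$

Write $X'=Y+(hR)'y_ne_n$, where $Y\in\mathcal O_1^\flat$ and $(hR)'\in h\mathcal O$. The left side is

$$
\phi'+\phi+hRy_n(w'+w)+(hR)'y_nw .
$$

By (3.2), the right side is

$$
Y\cdot P-\tfrac12|P|^2+(hR)'y_nw+h\,v^1\cdot(Y-P)+h^2\mathcal O .
$$

Since $(v-X')\cdot\nabla_Xy_n=b_n\in\mathcal O$, formula (3.1) gives $(P-Y)\cdot m\in h\mathcal O$. The leading term of $v^1$ is parallel to $m$, so

$$
v^1\cdot(Y-P)\in h\mathcal O+\mathcal O_1\cdot\mathcal O_1\subset\mathcal O_2 .
$$

The condition thus has the form $\phi'+\phi+hRy_n(w'+w)\in\mathcal O_2^\flat+h\mathcal O_2$ on $\mathbb S$. Taking the components $[0]$ and $[1]$ gives $\Theta'+\Theta=\mathcal G_2\in\mathcal O_2^\flat$. ∎

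## 4. Tame Estimate II: the Linearized Problem

### 4.1. The Good Unknowns

To a variation $V=(\hat R,\hat Z,\hat\phi,\hat w)$ of $U$ we associate the displacement $\xi=\hat R\,\alpha y+\hat Ze_n$. We then define a pair of functions on $\mathbb S$,

$$
\mathcal TV=(\sigma,\psi),\qquad \sigma=\xi\cdot N,\qquad \psi=D\vartheta^\sharp[V]-\xi\cdot v .
$$

The function $\psi$ is always extended to $B$ by $\Delta_X\psi=0$.

Write $\sigma=\sigma_0+h^{-1}y_n\sigma_1$ and $\psi=\psi_0+hy_n\psi_1$ on $\mathbb S$. By (3.6) and (3.2),

$$
(\sigma_0,\sigma_1)=\mathcal A^{-1}(\hat R,\hat Z),\qquad (\psi_0,\psi_1)=(\hat\phi,R\hat w)+\mathcal B(\hat R,\hat Z),
$$

with $\mathcal B$ of class $\mathcal O$. So the triangular map $V\mapsto(\sigma_0,\sigma_1,\psi_0,\psi_1)$ and its inverse are of class $\mathcal O$. The normalization by $h$ does not depend on $U$. Hence *the bilinear operator $\mathcal T^{-1}D\mathcal T$ is of class $\mathcal O$.*

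Consider the following system on $\mathbb S$:

$$
\begin{aligned}
\sigma'+b\cdot\nabla\sigma-\mu\sigma-N\cdot\nabla_X\psi&=f_1,\\
\psi'+b\cdot\nabla\psi+\psi+h^2q\,\sigma&=f_2 .
\end{aligned}\tag{4.1}
$$

We abbreviate it as $(\sigma,\psi)'=\mathcal L(\tau,U)(\sigma,\psi)+(f_1,f_2)$.

**Lemma 4.1.** *At every $(\tau,U)$,*

$$
\partial_\tau\mathcal T+D\mathcal T[\mathcal G]+\mathcal T\,D\mathcal G=\mathcal L\,\mathcal T .
$$

*Proof.* Fix $\tau_1$, $U$ and $V$. The family

$$
U+\epsilon V+(\tau-\tau_1)\,\mathcal G(\tau_1,U+\epsilon V)
$$

satisfies (3.4) at $\tau=\tau_1$ for all small $\epsilon$. Put $F=\varrho\circ X^{-1}$. In this proof $\partial_\tau$ and $\partial_\epsilon$ are taken at a fixed point of $\omega$. By Proposition 3.2 and (3.3), at $\tau=\tau_1$ we have in $\omega$

$$
(\partial_\tau+v\cdot\nabla_X)F=\mu F,\qquad \partial_\tau\vartheta+\vartheta+\tfrac12|v|^2=-h^2qF .
$$

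Differentiate in $\epsilon$ and restrict to $F=0$. There $\partial_\epsilon F=\sigma$, and $\partial_\epsilon\vartheta=\psi$ is harmonic. The operator $\partial_\tau+v\cdot\nabla_X$ pulls back to the derivative $(\cdot)'+b\cdot\nabla$, which is tangent to $\mathbb S$. We obtain (4.1) at $\tau_1$ with $f_1=f_2=0$. Since $U'=\mathcal G$ and $V'=D\mathcal G\,V$ at $\tau_1$, this is the stated identity. ∎

### 4.2. Tame Energy Estimate

Let $U$ be a path with all $[U]_s$ finite, not necessarily a solution. Assume that

$$
R,\quad R+\bar y\cdot\nabla R,\quad q\ \geq c_0>0\qquad\text{for all }\tau\geq\tau_0 .\tag{H}
$$

Below, $r_0$ is a large integer depending only on $n$.

**Proposition 4.2.** *System (4.1) with zero data at $\tau_0$ has a solution that is $C^1$ in time, smooth in space, and linear in $(f_1,f_2)$. It satisfies*

$$
\|(\sigma,\psi)(\tau)\|_s\le C_se^{\kappa\tau}\big(F_{s+r_0}+(1+[U]_{s+r_0})F_{r_0}\big),\qquad F_s=\sup_\tau\|(hf_1,f_2)\|_s .
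$$

*The exponent $\kappa$ depends only on $\alpha$, $c_0$ and a bound for $[U]_{r_0}$. It does not depend on $s$.*

*Proof.* **Step 1: a symmetric system.** Put

$$
W=G\nabla_h\psi\in\mathcal W_h,\qquad \chi=hJ\sigma,\qquad c=q/J .
$$

Then $hJ\,N\cdot\nabla_X\psi=\Gamma W$. The first equation of (4.1) becomes

$$
\chi'+b\cdot\nabla\chi+k\chi=\Gamma W+hJf_1,\qquad k=-\mu-(\partial_\tau+b\cdot\nabla)\log(hJ).
$$

For the second equation, note that

$$
\nabla_h(\psi'+b\cdot\nabla\psi+\psi)=G^{-1}(W'+b\cdot\nabla W)+KW,
$$

where

$$
K=(G^{-1})'+b\cdot\nabla G^{-1}+\big(1+\mathsf D^{-1}\mathsf D'+\mathsf D^{-1}(\nabla b)^T\mathsf D\big)G^{-1}.
$$

The only entries of $K$ that could be singular involve $h^{-1}\partial_nb_i$ with $i<n$. These are of class $\mathcal O$ by (3.5).

Now apply (2.5). The pair $Y=(W,\chi)$ satisfies, for all test pairs $\tilde Y=(\tilde W,\tilde\chi)$ with $\tilde W\in\mathcal W_h$,

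$$
\big\langle\mathsf M(Y'+b\cdot\nabla Y)+\mathsf KY,\tilde Y\big\rangle+\int_{\mathbb S}c\,\big(\chi\,\Gamma\tilde W-\tilde\chi\,\Gamma W\big)=\langle g,\tilde Y\rangle .\tag{4.2}
$$

The brackets denote the inner product of $L^2(B)^n\times L^2(\mathbb S)$, and

$$
\mathsf M=\operatorname{diag}(G^{-1},c),\qquad \mathsf K=\operatorname{diag}(K,ck),\qquad g=\big(\nabla_h(f_{2[0]}+y_nf_{2[1]}),\ hqf_1\big).
$$

By (H), $\mathsf M$ is uniformly positive. Put $\mathfrak n_s=1+[U]_{s+r_0}$. Then

$$
\|(\mathsf M,\mathsf M',\mathsf K)\|_{s+s_0}\le C_s\mathfrak n_s,\qquad \|(b,\mu)\|_{s+s_0}\le C_se^{-\tau/2}\mathfrak n_s .
$$

We solve (4.2) by Galerkin's method. We take $W$ and $\tilde W$ in $\mathcal W_h=\mathsf D\mathcal W_1$ of degree at most $d$, and $\chi,\tilde\chi$ of degree at most $d+1$. By Lemma 2.2 these spaces are invariant under $\Lambda$. The estimates below are uniform in $d$.

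**Step 2: the transport term.** The field $b$ lifts to the field $b\cdot\partial_y+\frac\mu2z\cdot\partial_z$, which is tangent to $S^{n+1}$. On $S^{n+1}$ and on $\mathbb S$ we can therefore write $b\cdot\nabla$ as a combination of infinitesimal rotations, with coefficients linear in $(b,\mu)$. Rotations are skew and commute with $\Lambda$. So (2.4) and an integration by parts give, for $s\geq2$,

$$
\begin{aligned}
\|\mathsf M\,b\cdot\nabla Y\|_{s-1}&\le C_s\big(e^{-\tau/2}\|Y\|_s+\mathfrak n_s\|Y\|_2\big),\\
\big|\langle\Lambda^s(\mathsf M\,b\cdot\nabla Y),\Lambda^sY\rangle\big|&\le C_s\big(e^{-\tau/2}\|Y\|_s+\mathfrak n_s\|Y\|_2\big)\|Y\|_s .
\end{aligned}
$$

**Step 3: the time derivative.** For an integer $s\geq2$ put

$$
\mathfrak r_s=e^{-\tau/2}\|Y\|_s+\|Y\|_{s-1/2}+\mathfrak n_s\big(\|Y\|_2+\|g\|_0\big)+\|g\|_s .
$$

The pair $\dot Y=Y'-\big((h'/h)W_ne_n,\,0\big)$ lies in the Galerkin space. Testing (4.2) with $\dot Y$ gives $\|Y'\|_0\le C(\|Y\|_1+\|g\|_0)$.

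Next test with $\Lambda^{2s-2}\dot Y$. By Lemma 2.2 the boundary integral is at most

$$
C\big(\|c\chi\|_{s-1/2}+\|c\,\Gamma W\|_{s-1}\big)\|\dot Y\|_{s-1}\le C_s\mathfrak r_s\|\dot Y\|_{s-1}.
$$

The commutator with $\mathsf M$ is controlled by (2.4) and absorbed by interpolation. With Step 2 we obtain

$$
\|Y'\|_{s-1}\le C_s\mathfrak r_s .\tag{4.3}
$$

**Step 4: the energy.** Let $\mathcal E_s=\langle\mathsf M\Lambda^sY,\Lambda^sY\rangle$. It is comparable to $\|Y\|_s^2$, with constants independent of $s$. Test (4.2) with $\Lambda^{2s}Y$.

Because $\Gamma\Lambda=\Lambda\Gamma$, the two leading boundary terms cancel. What remains of them is

$$
\int_{\mathbb S}\Big([\Lambda^s,c]\chi\cdot\Lambda^s\Gamma W-[\Lambda^s,c]\Gamma W\cdot\Lambda^s\chi\Big).
$$

This is at most $C_s\mathfrak r_s\|Y\|_s$. Indeed, use (2.4) with $\nu=\frac12$ in the first term and $\nu=0$ in the second, together with Lemma 2.2.

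The same bound holds for the transport term, for the source, and for the contributions of $[\Lambda^s,\mathsf K]Y$ and $[\Lambda^s,\mathsf M]Y'$. For the last of these we use (4.3). The only other terms are bounded by $(|\mathsf M'|_{C^0}+|\mathsf K|_{C^0})\|Y\|_s^2$. Hence

$$
\mathcal E_s'\le C\mathcal E_s+C_s\mathfrak r_s\|Y\|_s,
$$

with $C$ independent of $s$. By interpolation, $C_s\|Y\|_{s-1/2}\le\|Y\|_s+C_s'\|Y\|_2$. So for another constant $C$ independent of $s$,

$$
\mathcal E_s'\le\big(C+C_se^{-\tau/2}\big)\mathcal E_s+C_s\mathfrak n_s^2\big(\|Y\|_2^2+\|g\|_0^2\big)+C_s\|g\|_s^2 .
$$

For $s=2$ this inequality is closed, and Grönwall's lemma bounds $\|Y\|_2$ by a fixed exponential. We insert that bound for general $s$. The coefficient $C_se^{-\tau/2}$ is integrable, so it affects only the constant in front. The source $g$ costs a factor $h^{-1}\asymp e^{n\tau}$. After enlarging $r_0$, this gives the asserted estimate for $Y$.

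By these bounds and (4.3), the Galerkin approximations converge along a subsequence to a solution of (4.2). It is unique by the basic energy estimate, hence linear in the source.

**Step 5: recovery of $\psi$.** Put $\theta=\mathsf DG^{-1}W$. Since $\mathcal W_h^\perp=\nabla_hH^1_0$, equations (4.2) and (2.5) give

$$
\theta'+b\cdot\nabla\theta+(\nabla b)^T\theta+\theta=\nabla\Pi
$$

for a smooth function $\Pi$ with $\Pi=f_2-hc\chi$ on $\mathbb S$. Solve $\psi'+b\cdot\nabla\psi+\psi=\Pi$ with $\psi(\tau_0)=0$. By uniqueness for transport equations, $\nabla\psi=\theta$. Hence $\Delta_X\psi=0$, and $(\chi/(hJ),\psi)$ solves (4.1).

The operator $\theta\mapsto\int_0^1y\cdot\theta(\lambda y)\,d\lambda$ is of the kind treated in Lemma 2.1, so $\psi$ is estimated up to a constant. The mean of $\psi$ over $\mathbb S$ is estimated by averaging the second equation of (4.1). ∎

### 4.3. Tame Decay Estimate

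Write $\mathcal F(U)=U'-\mathcal G(\tau,U)$. Since $\mathcal G\in\mathcal O_1$, this residual lies in $\mathbf F$ and satisfies tame bounds. The same holds for its first two derivatives in directions belonging to $\mathbf E$.

**Proposition 4.3.** *Under (H) there is a linear map $\mathcal R(U):\mathbf F\to\mathbf E$ such that $V=\mathcal R(U)f$ satisfies*

$$
V'-D\mathcal G\,V=f-\mathcal T^{-1}D\mathcal T[\mathcal F(U)]\,V,\tag{4.4}
$$

$$
[V]_s\le C_s\big([\![f]\!]_{s+r}+(1+[U]_{s+r})[\![f]\!]_r\big).\tag{4.5}
$$

*The loss $r$ depends only on $n$ and $\kappa$. The constants depend also on a bound for $[U]_r$.*

*Proof.* Solve (4.1) with $(f_1,f_2)=\mathcal Tf$, and put $V=\mathcal T^{-1}(\sigma,\psi)$. By Lemma 4.1,

$$
(\mathcal TV)'=\mathcal L\mathcal TV+D\mathcal T[\mathcal F(U)]V+\mathcal T(V'-D\mathcal G\,V).
$$

This proves (4.4).

Say that $V$ has *order* $a$ if $\sup_\tau e^{-a\tau}\|V\|_s$ is bounded by the right side of (4.5), for all $s$ and some $r$ independent of $s$. The operator $\mathcal T^{-1}$ costs at most one factor $h^{-1}$. So by Proposition 4.2, $V$ has some finite order $a$, which we may take to be a positive integer.

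Write $V=(\hat\zeta,\hat\Theta)$ and $f=(f_\zeta,f_\Theta)$. We have $\mathcal G_1\in\mathcal O_1$, $\mathcal G_2\in\mathcal O_2$ and $\mathcal F(U)\in\mathbf F$. Hence (4.4) has the form

$$
\hat\Theta'+\hat\Theta=f_\Theta+e^{-\tau/2}\mathcal B_1V,\qquad \hat\zeta'=f_\zeta+\mathcal B_2\hat\Theta+e^{-\tau/2}\mathcal B_3V .
$$

The operators $\mathcal B_i(\tau)$ satisfy tame estimates uniformly in $\tau$, with a fixed loss of derivatives.

Suppose $V$ has order $a\in\frac14\mathbb Z$ with $a\geq0$. The first equation shows that $\hat\Theta$ has order $a-\frac12$. The two equations then give the same order for $V'$. Integrating from $\tau_0$, we see that $V$ has order $\max(a-\frac14,0)$.

Each such step costs a fixed number of derivatives. After finitely many steps $V$ has order $0$. One more step gives order $-\frac12$ for $\hat\Theta$ and $V'$, which is (4.5). ∎

Note that $\hat\zeta$ converges but need not tend to zero. Its limit is the correction to the terminal configuration.

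## 5. Proof of Theorem 1.1 and Theorem 1.2

Proposition 4.3 gives an inverse up to an error that is linear in the residual. This suffices for a Nash–Moser iteration [14, 21, 30]. We include a proof, modelled on [23], to show how the constants enter.

**Lemma 5.1.** *Let $\mathbf E,\mathbf F$ be Fréchet spaces with increasing norms $\|\cdot\|_s$ that satisfy the interpolation inequalities. Suppose $\mathbf E$ has operators $S_\theta$ such that, for $s'\geq s$,*

$$
\|S_\theta V\|_{s'}\le C_{s'}\theta^{s'-s}\|V\|_s,\qquad \|(1-S_\theta)V\|_s\le C_{s'}\theta^{s-s'}\|V\|_{s'} .
$$

*Let $r\ge1$. Let $\mathcal F$ map the ball $\|V\|_{2r}\le\delta$ of $\mathbf E$ to $\mathbf F$. Suppose there are linear maps $\mathcal F'(V)$ and $\mathcal R(V)$ such that, on this ball:*

1. $\|\mathcal F(V)\|_s\le C_s(1+\|V\|_{s+r})$ *and* $\|\mathcal R(V)f\|_s\le C_s\big(\|f\|_{s+r}+(1+\|V\|_{s+r})\|f\|_r\big)$;
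2. $\|\mathcal F'(V)H\|_0\le C\|H\|_r$ *and* $\|\mathcal F(V+H)-\mathcal F(V)-\mathcal F'(V)H\|_0\le C\|H\|_r^2$;
3. $\|\mathcal F'(V)\mathcal R(V)f-f\|_0\le C\|\mathcal F(V)\|_r\|f\|_r$.

*If $e=\|\mathcal F(0)\|_0$ is small enough, there is $V\in\mathbf E$ with $\mathcal F(V)=0$ and $\|V\|_s\le C_s'e^{4/5}$ for all $s$. The threshold for $e$, and each $C_s'$, depend on only finitely many of the constants.*

*Proof.* We may assume $e>0$. Put $\theta_0=e^{-1/10}\geq2$ and $\theta_{j+1}=\theta_j^{3/2}$. Starting from $V_0=0$, define

$$
H_j=\mathcal R(V_j)\mathcal F(V_j),\qquad V_{j+1}=V_j-S_{\theta_j}H_j .
$$

We prove by induction that $V_j$ stays in the ball and that $\|\mathcal F(V_j)\|_0\le\theta_j^{-10}$.

Hypothesis 1 gives $\|H_j\|_s\le C_s(1+\|V_j\|_{s+2r})$. Therefore

$$
1+\|V_{j+1}\|_{s+2r}\le C_s\theta_j^{2r}\big(1+\|V_j\|_{s+2r}\big).
$$

Since $\theta_{j+1}^{5r}=\theta_j^{7r}\theta_j^{r/2}$, it follows that $1+\|V_j\|_{s+2r}\le C_s\theta_j^{5r}$, with $C_s$ independent of $j$ and $\theta_0$. Hence

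$$
\|\mathcal F(V_j)\|_s+\|H_j\|_s\le C_s\theta_j^{5r}\qquad\text{for every }s.
$$

Interpolating with a very high norm gives $\|\mathcal F(V_j)\|_r\le C\theta_j^{-9}$, and so $\|H_j\|_0\le C\theta_j^{-9}$. A second interpolation gives $\|H_j\|_s\le C_s\theta_j^{-8}$ for every $s$. Thus $\|V_{j+1}\|_s\le C_s\theta_0^{-8}$, and $V_{j+1}$ lies in the ball when $\theta_0$ is large.

By hypotheses 2 and 3,

$$
\|\mathcal F(V_{j+1})\|_0\le C\big(\|\mathcal F(V_j)\|_r^2+\|(1-S_{\theta_j})H_j\|_r+\|H_j\|_r^2\big)\le C\theta_j^{-16}\le\theta_{j+1}^{-10}.
$$

This closes the induction. The sequence $V_j$ converges in every norm, and its limit has the stated properties. ∎

**Proposition 5.2.** *Let $U^0$ be a path with all $[U^0]_s$ finite that satisfies (H). If $e=[\![\mathcal F(U^0)]\!]_0$ is small enough, then (3.4) has a solution $U\in U^0+\mathbf E$ that satisfies (H) with $c_0/2$, and*

$$
[U-U^0]_s\le C_se^{4/5}.
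$$

*The threshold for $e$, and each $C_s$, depend only on $\alpha$, $c_0$ and bounds for finitely many $[U^0]_{s'}$. Moreover, for some $\zeta_\infty$ and all $s$,*

$$
\|\zeta-\zeta_\infty\|_s+\|\Theta\|_s=O(e^{-\tau}).\tag{5.1}
$$

*Proof.* Apply Lemma 5.1 to $V\mapsto\mathcal F(U^0+V)$, with the spectral cutoffs of $\Lambda$ as smoothing operators.

On a small ball of $[\cdot]_{r_0}$, hypothesis (H) holds with $c_0/2$. This fixes $\kappa$, and then $r$. Hypotheses 1 and 2 follow from $\mathcal G\in\mathcal O_1$ and (4.5). Hypothesis 3 follows from (4.4) and (4.5) after enlarging $r$, because $\mathcal T^{-1}D\mathcal T$ is of class $\mathcal O$.

For the solution, $\mathcal G_2\in\mathcal O_2$ gives

$$
\|\Theta'+\Theta\|_s\le C_s\big(e^{-\tau}+\|\Theta\|_{s+r}\big)^2 .
$$

Starting from $\Theta=O(e^{-\tau/2})$, we obtain first $\Theta=O((1+\tau)e^{-\tau})$ and then $\Theta=O(e^{-\tau})$. Finally $\zeta'=\mathcal G_1=O(e^{-\tau})$. ∎

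By Proposition 3.2, such a path yields a smooth solution of (E) with $\eta=tX$. It satisfies the Taylor sign condition since $q>0$, so it is the unique solution with its data. We have $u\circ\eta-\eta/t=P+hv^1$ and $p\circ\eta=h^2\varrho q$. Hence (5.1) and (H) imply (1.3).

*Proof of Theorem 1.1.* Take $\tau_0=0$ and $\alpha=A/t$. By Appendix A, the ellipsoid corresponds to a solution $U_*$ of (3.4) that satisfies (H) and has all $[U_*]_s$ finite.

We first put the data in the form (2.3). Extend $\eta_0$ to a smooth diffeomorphism of $\mathbb R^n$ that is $C^k$-close to $A(1)y$, and put $f=|\eta_0^{-1}|^2-1$. For real parameters $(R,Z)$ near $(1,0)$ let

$$
F(y;R,Z)=f\big(R\,\alpha(0)y+Ze_n\big).
$$

We want $F=0$ on $\mathbb S$, that is, $F_{[0]}=F_{[1]}=0$. For each $\bar y\in\mathbb D$ these are two equations for $(R,Z)$. For the unperturbed ellipsoid they read

$$
R^2+Z^2/h^2=1,\qquad 2RZ/h=0,
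$$

and their Jacobian at $(1,0)$ is invertible. By Lemma 2.1 and the implicit function theorem there is a smooth solution $(R,Z)(\bar y)$. It is as close to $(1,0)$ as we like in any prescribed norm, provided $k$ is large and $\varepsilon$ is small. The embedded sphere $X(\mathbb S)$ lies in $\partial\Omega_0$, so it equals $\partial\Omega_0$, and $X(B)=\Omega_0$.

Normalize the potential of $u_0$ to agree with that of the ellipsoid at the origin. This determines $\vartheta$. Put $\phi=\vartheta_{[0]}$ and $w=\vartheta_{[1]}/(hR)$. We obtain a smooth state $U^{\rm in}$, close to $U_*(0)$ in any prescribed norm.

Now let

$$
U^0=U_*+e^{-\tau}\big(U^{\rm in}-U_*(0)\big).
$$

Then $[\![\mathcal F(U^0)]\!]_0\le C\|U^{\rm in}-U_*(0)\|_r$. For $k$ large and $\varepsilon$ small, Proposition 5.2 gives a global solution with $U(0)=U^{\rm in}$, and $[U-U_*]_s$ is as small as we like for any prescribed $s$. Since $u\circ\eta=X+v$ is of class $\mathcal O$, this gives the bound by $\delta$. ∎

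*Proof of Theorem 1.2.* Take $\tau_0=\log T$ and $\alpha=\operatorname{diag}(1,\dots,1,e^{-n\tau})$. The data correspond to the state $(R^0,Z^0,0,0)$. Let $U^0$ be the constant path with this value.

The norms $[U^0]_s$ do not depend on $T$. By (3.3), hypothesis (H) holds with a fixed $c_0$ once $T$ is large. Since $\mathcal G\in\mathcal O_1$ and $\Theta=0$, we have $\mathcal F(U^0)=O(e^{-\tau})$. Therefore $[\![\mathcal F(U^0)]\!]_0\le CT^{-1/2}$.

Proposition 5.2 applies for large $T$, and it gives $\|\zeta_\infty-(R^0,Z^0)\|_s\le C_sT^{-2/5}$. ∎

## Appendix A. Dirichlet's Ellipsoids

System (1.1) is the geodesic equation of the closed hypersurface $\{a_i>0,\ \prod a_i=1\}\subset\mathbb R^n$. Its solutions are therefore global and have constant speed.

For a non-stationary solution $\lambda>0$, so each $a_i$ is positive and strictly convex. Hence $\dot a_i(\infty)\geq0$ exists, and it is positive exactly when $\dot a_i>0$ at some time. Thus flattening is an open condition. For $n=2$ it always holds, since $\dot a_1/a_1=-\dot a_2/a_2\ne0$.

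**Asymptotics.** Suppose $A$ is flattening. For $i<n$ we have $a_i\asymp t$ and $\dot a_i/a_i=O(1/t)$. The constraint then gives $a_n\asymp t^{1-n}$ and $\dot a_n/a_n=O(1/t)$. So $\lambda=O(t^{-2n})$.

For $i<n$ the derivative of $t\dot a_i-a_i$ is $t\lambda/a_i$, which is integrable. Hence $\beta_i:=\alpha_i'/\alpha_i=O(e^{-\tau})$, and $\beta_n+n=-\sum_{i<n}\beta_i=O(e^{-\tau})$. In these variables (1.1) reads

$$
\beta_i'+\beta_i+\beta_i^2=\frac{\lambda}{\alpha_i^2},\qquad \lambda=h^2\,\frac{\sum_j(1+\beta_j)^2}{1+h^2\sum_{j<n}\alpha_j^{-2}} .
$$

Repeated differentiation of the equations with $i<n$ proves (2.2).

The rescaled potential is $\frac12\sum\beta_iX_i^2+\gamma(\tau)$, where $\gamma'+\gamma=-\lambda/2$. In particular $\gamma=O(e^{-\tau})$. The corresponding state $U_*$ has $R=1$, $Z=w=0$ and

$$
\phi=\tfrac12\sum_{i<n}\beta_i\alpha_i^2y_i^2+\tfrac12\beta_nh^2(1-|\bar y|^2)+\gamma .
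$$

So all $[U_*]_s$ are finite. Finally $q=\lambda/h^2$ is positive and tends to $n(n-1)$, which gives (H).

**Almost every ellipsoid is flattening when $n=3$.** Consider unit speed geodesics that are not flattening. After relabelling, $\dot a_2<0$ and $\dot a_3<0$ for all $t$, while $\dot a_1>0$ and $a_1\to\infty$.

Fix $L$, and suppose that $a_i(1)\le L$ for all $i$. For every $\rho\geq L$ the geodesic crosses the curve

$$
\{a_1=\rho,\ a_2\le L,\ a_3\le L\}
$$

transversally. This curve has length at most $2L$. At the crossing,

$$
\frac{|\dot a_2|}{a_2}+\frac{|\dot a_3|}{a_3}=\frac{\dot a_1}{a_1}\le\frac1\rho .
$$

So the velocity component $\varsigma$ along the curve satisfies $|\varsigma|\le L/\rho$.

The geodesic flow preserves the measure $dl\,d\varsigma$ on transversal sections, where $l$ is arc length. The crossings of our geodesics with the fixed section $a_1=L$ therefore have measure at most $4L^2/\rho$, for every $\rho$. They form a null set, and so do the orbits through them. Take the union over integers $L$ and over the labellings. ∎
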